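\documentclass[11pt]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\HL}{\mathrm{HL}}
\newcommand{\DHL}{\mathrm{DHL}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\eps}{\varepsilon}

\title{The growth rate of Halpern--L\"auchli numbers}
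\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Halpern--L\"auchli theorem states that if the level product of $d$ sufficiently tall trees is colored with $r$ colors, then the trees have strong subtrees of height $k$, on a common set of levels, whose level product is monochromatic. For a single tree, Pach, Solymosi and Tardos determined how tall it has to be. For several trees the published bounds are not elementary, and for the density version of the theorem they are of Ackermann type in $d$. In this paper we determine the growth rate of these numbers. If the branching numbers are fixed and their product is $B$, then $O(B^k r\log r)$ levels suffice, both for $r$ colors and for sets of density $1/r$. The dependence on $r$ is optimal up to a constant factor, and for $d\ge2$ exponential growth in $k$ is necessary. The subtrees we find are self-similar, and for such subtrees $B^k$ is the exact order of magnitude.
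\end{abstract}

\section{Introduction}

Write $[b]=\{0,\dots,b-1\}$ and view the finite words over $[b]$ as a rooted $b$-ary tree. A \emph{strong subtree of height $k$} is a family of words $s_\sigma$, indexed by the words $\sigma$ of length less than $k$, such that the length of $s_\sigma$ depends only on the length of $\sigma$, and $s_{\sigma p}$ begins with $s_\sigma p$ for every letter $p$. Given integers $b_1,\dots,b_d\ge2$, let
\[ \Omega_n=[b_1]^n\times\dots\times[b_d]^n . \]
The set $\Omega=\bigcup_{n\ge0}\Omega_n$ is the \emph{level product} of the $d$ trees, and we call its elements \emph{points}. If $S_1,\dots,S_d$ are strong subtrees of height $k$ which occupy the same $k$ levels of their respective trees, we call $(S_1\times\dots\times S_d)\cap\Omega$ a \emph{replica} of height $k$. The \emph{Halpern--L\"auchli number} $\HL(k,r)$ is the least $N$ such that every $r$-coloring of $\Omega_0\cup\dots\cup\Omega_{N-1}$ has a monochromatic replica of height $k$. Its dependence on $\bb=(b_1,\dots,b_d)$ is left implicit. That it is finite follows from a theorem proved by Halpern and L\"auchli~\cite{HL} in 1966. Their theorem is the pigeonhole principle behind Milliken's tree theorem~\cite{Mil} and much of Ramsey theory for trees, see the books~\cite{DK,Tod}.

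In the late 1960s Laver conjectured that the theorem has a density version. Bicker and Voigt~\cite{BV} proved this for one tree, and Dodos, Kanellopoulos and Karagiannis~\cite{DKK} proved it in general. Dodos, Kanellopoulos and Tyros~\cite{DKT} then established the following finite form. There is an $N$ such that every set $D\subseteq\Omega$ which has density at least $\eps$ in $\Omega_\ell$ for at least $N$ values of $\ell$ contains a replica of height $k$. We denote the least such $N$ by $\DHL(k,\eps)$; in~\cite{DKT} it is called $\mathrm{UDHL}$.

For $d=1$ these numbers are well understood. Following work of Furstenberg and Weiss~\cite{FW}, Pach, Solymosi and Tardos~\cite{PST} showed that $\HL(k,r)=\Theta(kr\log r)$ for the binary tree, and their counting argument shows that $\DHL(k,\eps)$ is linear in $k$. For $d\ge2$ the picture is very different. Primitive recursive bounds on $\HL(k,r)$ were given by Soki\'c~\cite{Sok}, see also~\cite{DK,DKT}. They rest on Shelah's bounds~\cite{Sh} for the Hales--Jewett theorem, and are therefore not bounded by any tower of fixed height. The bounds on $\DHL(k,\eps)$ in~\cite{DKT} are larger still, being of Ackermann type in $d$. The density theorem can also be deduced from the density Hales--Jewett theorem~\cite{DKT2}, but this does not lead to elementary bounds either, even with the primitive recursive estimate recently announced by Shelah~\cite{Sh2}. Arithmetic patterns in full Cartesian products of trees, which are a different matter, have been studied in~\cite{BF,FS}. This leaves the following problem open.

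\begin{problem}\label{prob:main}
For $d\ge2$, how fast do $\HL(k,r)$ and $\DHL(k,\eps)$ grow with the height $k$, and how fast with $r$ and $1/\eps$?
\end{problem}

We show that the growth is exponential in $k$, of order $r\log r$ in $r$, and of order $\eps^{-1}\log\eps^{-1}$ in $1/\eps$. Our starting point is an idea which Brada\v{c}, Fox and Sudakov~\cite{BFS} used to bound multicolor Ramsey numbers of $3$-graphs. They collapse a part of the target hypergraph to one vertex. By supersaturation, they find a single copy of the remaining part for which the collapsed vertex can be placed anywhere in a dense set, and they continue inside this set. We use the following analogue for trees, in which points are concatenated coordinatewise and $\Sigma=\Omega_1$.

\begin{defn}\label{def:collapse}
A \emph{fan} of length $m\ge1$ is a family $F$ of words $u_{i,p}\in[b_i]^m$, for $1\le i\le d$ and $p\in[b_i]$, such that $u_{i,p}$ begins with the letter $p$. For $\bp\in\Sigma$, put $F(\bp)=(u_{1,p_1},\dots,u_{d,p_d})$. If $E\subseteq\Omega_n$ and $m\le n$, the set obtained from $E$ by \emph{collapsing} $F$ is
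\[ E/F=\{\bt\in\Omega_{n-m} : \bt F(\bp)\in E \text{ for all } \bp\in\Sigma\}. \]
\end{defn}

Given a point $\bt$ and fans $F_1,\dots,F_{k-1}$, the points
\[ \bt F_1(\bp_1)\cdots F_j(\bp_j),\qquad 0\le j\le k-1,\quad \bp_1,\dots,\bp_j\in\Sigma, \]
form a replica of height $k$ with root $\bt$. We call such a replica \emph{uniform}. In each of its $d$ subtrees, all nodes on a given level are continued by the same words. Let $\HL^*(k,r)$ and $\DHL^*(k,\eps)$ be defined as before, except that the replica is required to be uniform. Throughout the paper, let
\[ B=b_1\cdots b_d,\qquad b=\max_i b_i,\qquad Q=\prod_{i=1}^d \frac{b_i^{b_i}}{b_i!},\qquad K=2\prod_{i=1}^d b_i^{b_i}. \]
Our main result is the following.

\begin{theorem}\label{thm:main}
There are constants $c,C>0$, depending only on $\bb$, such that the following hold for all integers $k,r\ge2$.
\begin{enumerate}[label=\alph*)]
\item\label{part:general} $c\,r\big((B/b)^k+k\log r\big)\le \HL(k,r)\le C B^k r\log r$.
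\item\label{part:uniform} $c\,r\big(B^k+k\log r\big)\le \HL^*(k,r)\le C B^k r\log r$.
\item\label{part:density} For $0<\eps<1/2$, the bounds in \ref{part:general} and \ref{part:uniform} hold for $\DHL(k,\eps)$ and $\DHL^*(k,\eps)$, respectively, with $1/\eps$ in place of $r$.
\end{enumerate}
\end{theorem}

Thus $\HL(k,r)=\Theta(r\log r)$ for fixed $k$. For fixed $r$ we have $\HL^*(k,r)=\Theta(B^k)$, and $\HL(k,r)=2^{\Theta(k)}$ as soon as $d\ge2$. We do not determine the base of the last exponential, which lies between $B/b$ and $B$. The constants are explicit. For instance, for $d$ binary trees the proof gives
\[ \frac{r}{12d}\,2^{(d-1)(k-1)}\le \HL(k,r)\le \big\lceil 400\cdot 2^{dk}\,r\,(d+\log r)\big\rceil , \]
so the growth in the number of trees is exponential as well.

The introduction ends with two examples illustrating Definition~\ref{def:collapse}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, where we first treat the upper bounds, then the lower bounds, and finally combine them. Section~\ref{sec:examples} gives two further settings in which the method applies, and Section~\ref{sec:concluding} lists some open questions.

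All logarithms are to base $2$. A point $\bx\in\Omega_n$ has \emph{level} $|\bx|=n$. For $\ell\le n$, its \emph{prefix} $\bx|_\ell\in\Omega_\ell$ consists of the first $\ell$ letters of each coordinate, and this prefix is \emph{proper} if $\ell<n$. The \emph{density} of $E\subseteq\Omega_n$ is $\mu(E)=|E|/B^n$.

\subsection{About collapsing}\label{sec:about}

Nothing in this subsection is used in the proofs. Take two binary trees and write $x_j$ for the $j$-th letter of a word $x$.

Even if $E\subseteq\Omega_n$ is dense, there can be levels on which every set $E/F$ is empty. If $E$ consists of the pairs $(x,y)$ with $x_j=0$ for all $j\in J$, then no fan can be attached on level $j-1$ for any $j\in J$. Here each blocked level costs a factor of $2$ in density, so a set of density $\delta$ blocks only $\log(1/\delta)$ levels in this way.

Some obstructions cannot be seen from densities at all. Fix $j<n$ and let $E$ consist of the pairs $(x,y)$ with $x_jy_j+x_n+y_n\equiv0\pmod 2$. Exactly half of the extensions to level $n$ of any point of a smaller level lie in $E$. Still, no fan can be attached on level $j-1$. Such a fan would give bits $\alpha_p,\beta_q$ with $pq+\alpha_p+\beta_q\equiv0$ for all $p,q\in\{0,1\}$, and these four congruences add up to $1\equiv0$. The obstruction is detected by the number of $2\times2$ boxes in $E$. Their proportion is $3/32$ among the extensions of a point of level $j-1$, and it rises to $1/8$ on level $j$. We will see that every blocked level causes such a rise.

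\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Upper bounds}

\textbf{Proof sketch}\\
We describe the argument for two binary trees and a set $D$ of constant density on each of $N$ levels. The replica is built backwards, from its last level to its root. At each stage the part already built has been collapsed to a single point. This means that the fans have been fixed once and for all, and we only remember a set $E$, of some density $\delta$, of points which can serve as their root.

To add a level, we need a fan $F$ for which $D\cap(E/F)$ is dense. As in~\cite{BFS}, we show that there are many pairs $(\bt,F)$ with $\bt\in D\cap(E/F)$ and then fix the most popular $F$. By Cauchy--Schwarz, a random $2\times 2$ box lies in $E$ with probability at least $\delta^4$, so we hope for a new density of about $\delta^4$. However, the box has to branch exactly at $\bt$ in both trees, and $\bt$ has to lie in $D$. Since $\delta$ becomes doubly exponentially small in $k$, we cannot afford to spend $1/\delta$ levels on these two requirements.

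Instead we walk away from the root of $\Omega$, always moving to the child above which boxes in $E$ are most frequent. This frequency starts at $\delta^4$ or more and never decreases. Moreover, it grows by a constant factor whenever fans are scarce at the current point. So fans are plentiful at all but $O(\log(1/\delta))$ points of the walk. The walk ends in $E$, and we arrange in advance that \emph{every} point of $E$ has many prefixes in $D$. Hence the walk meets $D$ at a point where fans are plentiful. One step of the construction therefore uses up $O(\log(1/\delta))$ prefixes and roughly multiplies $\log(1/\delta)$ by $4$, so that $O(4^k)$ levels are enough.

We now give the details. The first lemma is the well-known H\"older inequality for boxes (see e.g.~\cite{Gow,Hat}), whose proof we recall. Let $X=X_1\times\dots\times X_d$ be a product of nonempty finite sets. Choose $u_{i,p}\in X_i$, for $1\le i\le d$ and $p\in[b_i]$, independently and uniformly, and put $U(\bp)=(u_{1,p_1},\dots,u_{d,p_d})$. For a family $\calA=(A_\bp)_{\bp\in\Sigma}$ of subsets of $X$, let $\Lambda(\calA)$ be the probability that $U(\bp)\in A_\bp$ for all $\bp\in\Sigma$. If all members of the family equal $A$, we write $\Lambda(A)$.

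\begin{lemma}\label{lem:holder}
We have $\Lambda(\calA)\le\prod_{\bp\in\Sigma}\Lambda(A_\bp)^{1/B}$. In particular, $\Lambda(A)\ge(|A|/|X|)^B$ for every $A\subseteq X$.
\end{lemma}

\begin{proof}
Fix $i$. For $a\in[b_i]$, let $\calA^{i\to a}$ be the family whose member with index $\bp$ is $A_{\bp'}$, where $\bp'$ is $\bp$ with its $i$-th coordinate replaced by $a$. Expose all $u_{j,q}$ with $j\ne i$, and let $\phi_a$ be the conditional probability that $U(\bp)\in A_\bp$ for all $\bp$ with $p_i=a$. The only unexposed variable on which this event depends is $u_{i,a}$. Hence $\Lambda(\calA)=\mathbb{E}\prod_a\phi_a$ and $\Lambda(\calA^{i\to a})=\mathbb{E}\,\phi_a^{b_i}$, and H\"older's inequality gives
\[ \Lambda(\calA)\le\prod_{a\in[b_i]}\Lambda(\calA^{i\to a})^{1/b_i}. \]
Apply this for $i=1,\dots,d$ in turn. After the substitutions $1\to a_1,\dots,d\to a_d$, every member of the family equals $A_\ba$, which proves the first claim. For the second, let one member of the family be $A$ and all the others be $X$.
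\end{proof}

Let $E\subseteq\Omega_n$ and let $\bt$ be a point of level $\ell\le n$. Put $E_\bt=\{\by\in\Omega_{n-\ell}:\bt\by\in E\}$ and
\[ h_E(\bt)=\Lambda(E_\bt), \]
where $X_i=[b_i]^{n-\ell}$. By Lemma~\ref{lem:holder},
\begin{equation}\label{eq:sidorenko}
h_E(\bt)\ge\mu(E_\bt)^B .
\end{equation}
On level $n$, the function $h_E$ is the indicator of $E$. If $\ell<n$, let $f_E(\bt)$ be the probability that $\bt\in E/F$, where $F$ is a uniformly random fan of length $n-\ell$. Call $\bt$ \emph{good} for $E$ if $f_E(\bt)\ge h_E(\bt)/2$, and \emph{bad} otherwise. The next lemma describes the walk from the sketch.

\begin{lemma}\label{lem:walk}
Let $E\subseteq\Omega_n$ have density at least $\eta>0$. Then there is a point $\bx\in E$ such that $h_E(\bx|_\ell)\ge\eta^B$ for all $\ell\le n$, and at most $2QB\log(1/\eta)$ proper prefixes of $\bx$ are bad for $E$.
\end{lemma}

\begin{proof}
Consider a point $\bt$ with $|\bt|<n$, and let $h^*=\max_{\ba\in\Sigma}h_E(\bt\ba)$. In the experiment defining $h_E(\bt)$, condition on the first letters $c_{i,p}$ of the words $u_{i,p}$. Writing $\bc(\bp)=(c_{1,p_1},\dots,c_{d,p_d})$, the conditional probability of success is $\Lambda\big((E_{\bt\bc(\bp)})_{\bp\in\Sigma}\big)$. By Lemma~\ref{lem:holder}, this is at most $h^*$. In particular, $h^*\ge h_E(\bt)$.

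With probability $1/Q$, the map $p\mapsto c_{i,p}$ is a permutation of $[b_i]$ for every $i$. In this case, relabeling the words by their first letters produces a uniformly random fan and does not change the set $\{U(\bp):\bp\in\Sigma\}$. So the conditional probability of success is then exactly $f_E(\bt)$, and therefore
\[ h_E(\bt)\le\frac1Q\,f_E(\bt)+\Big(1-\frac1Q\Big)h^* . \]
Since $Q\ge2$, it follows that if $\bt$ is bad, then
\begin{equation}\label{eq:increment}
h^*\ge\frac{2Q-1}{2Q-2}\,h_E(\bt)\ge\Big(1+\frac1{2Q}\Big)h_E(\bt).
\end{equation}

Now start at the point of level $0$, where $h_E\ge\eta^B$ by~\eqref{eq:sidorenko}, and repeatedly move from $\bt$ to a point $\bt\ba$ which maximizes $h_E$. The value of $h_E$ never decreases along this walk. Hence the walk ends in a point $\bx\in\Omega_n$ with $h_E(\bx)>0$, that is, $\bx\in E$. If $s$ proper prefixes of $\bx$ are bad, then $(1+\frac1{2Q})^s\eta^B\le1$ by~\eqref{eq:increment}. As $\log(1+y)\ge y$ for $0\le y\le1$, we get $s\le2QB\log(1/\eta)$.
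\end{proof}

Applying this lemma repeatedly gives the supersaturation statement which lets us collapse one fan.

\begin{lemma}\label{lem:collapse}
Let $E\subseteq\Omega_n$ have density at least $\delta>0$, and let $G\subseteq\Omega$ be contained in at most $M$ levels. Suppose that every point of $E$ has more than $2QB\log(2/\delta)$ proper prefixes in $G$. Then there is a fan $F$ such that
\[ \mu\big(G\cap(E/F)\big)\ge\frac{(\delta/2)^B}{2M}. \]
\end{lemma}

\begin{proof}
We define sets $E=E^1\supseteq E^2\supseteq\cdots$, stopping as soon as the density drops below $\delta/2$. If $\mu(E^j)\ge\delta/2$, apply Lemma~\ref{lem:walk} to $E^j$ with $\eta=\delta/2$. The resulting point of $E^j$ has more proper prefixes in $G$ than it has bad ones. So one of its proper prefixes $\bt_j\in G$ is good for $E^j$. Let $\rho_j=\mu(E^j_{\bt_j})$. By Lemma~\ref{lem:walk} and~\eqref{eq:sidorenko},
\[ f_E(\bt_j)\ge f_{E^j}(\bt_j)\ge\tfrac12h_{E^j}(\bt_j)\ge\tfrac12\max\{\rho_j,\delta/2\}^B\ge\tfrac12\rho_j(\delta/2)^{B-1}. \]
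Obtain $E^{j+1}$ from $E^j$ by deleting all points with prefix $\bt_j$. This deletes at least one point and lowers the density by exactly $B^{-|\bt_j|}\rho_j$.

The points $\bt_j$ are distinct, since $\bt_j$ is a prefix of a point of $E^j$ but of no point of $E^{j+1}$. When the process stops, the density has dropped by at least $\delta/2$. Hence
\[ \sum_{\bt\in G,\ |\bt|<n}B^{-|\bt|}f_E(\bt)\ge\tfrac12(\delta/2)^{B-1}\sum_jB^{-|\bt_j|}\rho_j\ge\tfrac12(\delta/2)^B . \]
Some level $\ell<n$ contributes at least a $1/M$ fraction of the sum on the left. This contribution is the expectation of $\mu(G\cap(E/F))$ for a uniformly random fan $F$ of length $n-\ell$, so some $F$ is as required.
\end{proof}

Next we iterate, much as in the proof of Szemer\'edi's cube lemma~\cite{Sz}. A loss in an early step is raised to the power $B$ in each later step. For this reason we keep the early roots within a small number of levels.

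\begin{lemma}\label{lem:iterate}
Let $k\ge2$ and $0<\eps\le1$, and put $S=100\,QB^{k-1}\log(Q/\eps)$. Let $D\subseteq\Omega$, and let $E\subseteq\Omega_n$ have density at least $\eps/4$. Suppose that
\begin{enumerate}[label=(\roman*)]
\item\label{cond:many} every point of $E$ has at least $\lfloor S\rfloor$ proper prefixes in $D$;
\item\label{cond:window} for each integer $1\le m\le S$ there is a set of at most $5m/\eps$ levels which contains, for every $\bx\in E$, the $m$ longest proper prefixes of $\bx$ that lie in $D$.
\end{enumerate}
Then there is a uniform replica of height $k$ whose last level lies in $E$ and whose other levels lie in $D$.
\end{lemma}

\begin{proof}
Let $z=\log(Q/\eps)\ge1$ and $A=20z$. Put $m_0=0$ and $m_j=m_{j-1}+\lceil2AQB^j\rceil$. Since $B\ge2$, we have $m_j\le4AQB^j+j\le5AQB^j$. In particular, $m_{k-1}\le S$.

For $\bx\in E$ and $1\le m\le S$, let $\bx^{(m)}$ be the $m$-th longest proper prefix of $\bx$ that lies in $D$. It exists by~\ref{cond:many}. Put $G_0=E$ and, for $1\le j\le k-1$,
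\[ G_j=\{\bx^{(m)}:\bx\in E,\ m_{j-1}<m\le m_j\}\subseteq D. \]
By~\ref{cond:window}, the set $G_j$ is contained in at most $M_j=25AQB^j/\eps$ levels. Furthermore,
\begin{equation}\label{eq:prefixes}
\text{every point of $G_{j-1}$ has at least $2AQB^j$ proper prefixes in $G_j$.}
\end{equation}
Indeed, such a point is either some $\bx\in E$ or some $\bx^{(m)}$ with $m\le m_{j-1}$. In both cases, all $\bx^{(m')}$ with $m_{j-1}<m'\le m_j$ are proper prefixes of it.

Define $\lambda_0=\log(8/\eps)$ and $\lambda_j=B\lambda_{j-1}+\log(4M_j)$. We have $\sum_{i\ge1}B^{-i}\le1$ and $\sum_{i\ge1}iB^{-i}\log B=B\log B/(B-1)^2\le2$. Therefore, for all $j\ge0$,
\begin{equation}\label{eq:lambda}
\frac{\lambda_j}{B^j}\le\log\frac8\eps+\log\frac{100AQ}{\eps}+2=\log64000+\log z+\log\frac{Q}{\eps^2}<16+3z<A .
\end{equation}

We now find fans $F_1,\dots,F_{k-1}$ and sets $E_j\subseteq G_j$, each contained in one level, such that $\mu(E_j)\ge2^{1-\lambda_j}$ and $E_j\subseteq E_{j-1}/F_j$. Start with $E_0=E$, which has density at least $\eps/4=2^{1-\lambda_0}$. Suppose $E_{j-1}$ has been found, and let $\delta=2^{1-\lambda_{j-1}}$. By~\eqref{eq:lambda},
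\[ 2QB\log(2/\delta)=2QB\lambda_{j-1}<2AQB^j . \]
So by~\eqref{eq:prefixes}, Lemma~\ref{lem:collapse} applies to $E_{j-1}$ and $G_j$. It gives a fan $F_j$ for which $E_j=G_j\cap(E_{j-1}/F_j)$ has density at least $2^{-B\lambda_{j-1}}/(2M_j)=2^{1-\lambda_j}$.

The set $E_{k-1}$ is nonempty, so pick $\bt\in E_{k-1}$. By the definition of collapsing and induction on $j$, all points $\bt F_{k-1}(\bp_1)\cdots F_{k-j}(\bp_j)$ lie in $E_{k-1-j}$. Hence the root $\bt$ and the fans $F_{k-1},\dots,F_1$, in this order, define the required replica.
\end{proof}

It remains to find the set $E$ from which the iteration starts. For this we use the discrete form of the rising sun lemma of F.~Riesz. Note that $D$ only needs to be dense on average.

\begin{proposition}\label{prop:upper}
Let $k\ge2$, $0<\eps\le1$ and $N\ge400\,QB^{k-1}\eps^{-1}\log(Q/\eps)$. If $\ell_1<\dots<\ell_N$ and $D\subseteq\Omega$ satisfy $\sum_{i=1}^N\mu(D\cap\Omega_{\ell_i})\ge\eps N$, then $D$ contains a uniform replica of height $k$.
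\end{proposition}

\begin{proof}
We may assume that $D$ is contained in the levels $\ell_1,\dots,\ell_N$. Let $S$ be as in Lemma~\ref{lem:iterate}, so that $S\le\eps N/4$. For $\bx\in\Omega_{\ell_N}$, let $a_i=1$ if $\bx|_{\ell_i}\in D$ and $a_i=0$ otherwise. Call an index $i$ \emph{leading} for $\bx$ if
\[ a_{i-w+1}+\dots+a_i\ge\eps w/2\qquad\text{for all }1\le w\le i. \]
Taking $w=1$ shows that $a_i=1$ for every leading index $i$.

We claim that at least $\sum_ia_i-\eps N/2$ indices are leading. Take the largest index which is not leading, and an interval ending at it on which the average of the $a_i$ is less than $\eps/2$. Then do the same among the indices to the left of this interval, and so on. This covers all indices which are not leading by disjoint intervals, on which the $a_i$ sum to at most $\eps N/2$ in total. The claim follows.

Call a leading index $i$ \emph{useful} if $a_1+\dots+a_{i-1}\ge\lfloor S\rfloor$. At most $S$ leading indices are not useful. So for a uniformly random $\bx$, the expected number of useful indices is at least $\eps N-\eps N/2-S\ge\eps N/4$. Hence some index $i$ is useful with probability at least $\eps/4$. This event depends only on $\bx|_{\ell_i}$, so it defines a set $E\subseteq D\cap\Omega_{\ell_i}$ of density at least $\eps/4$.

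Condition~\ref{cond:many} of Lemma~\ref{lem:iterate} holds because $i$ is useful. To check~\ref{cond:window}, fix $m$ and let $w=\lceil2(m+1)/\eps\rceil\le5m/\eps$. If $w>i$, the levels $\ell_1,\dots,\ell_i$ will do. Otherwise, since $i$ is leading, every point of $E$ has at least $m+1$ prefixes in $D$, including itself, on the levels $\ell_{i-w+1},\dots,\ell_i$. These levels then contain its $m$ longest proper prefixes in $D$. So Lemma~\ref{lem:iterate} applies, and as $E\subseteq D$, the replica it gives lies in $D$.
\end{proof}

\subsection{Lower bounds}

We begin with the dependence on $k$, for which we stack copies of a random coloring. We will use the following observation twice. If the root of a replica has level at least $a$, then all its points have the same prefix of level $a$, and deleting this prefix gives a replica again. The new replica is uniform if the old one was.

\begin{lemma}\label{lem:random}
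For all $k,r\ge2$,
\[ \HL(k,r)\ge\frac{r\,(B/b)^{k-1}}{12\log B}\qquad\text{and}\qquad \HL^*(k,r)\ge\frac{r\,B^{k-1}}{12\log K}. \]
\end{lemma}

\begin{proof}
Color the first $n$ levels with two colors uniformly at random. The last level of a replica of height $k$ has $B^{k-1}$ points, so it is monochromatic with probability $2^{1-B^{k-1}}\le2^{-B^{k-1}/2}$. This last level is determined by $b_i^{k-1}$ words of length less than $n$ in the $i$-th tree, for each $i$. Hence there are fewer than $\prod_ib_i^{nb_i^{k-1}}\le B^{nb^{k-1}}$ possibilities for it. By the union bound, some $2$-coloring of the first $n$ levels has no monochromatic replica of height $k$, provided that
\[ n\le y:=\frac{(B/b)^{k-1}}{2\log B}. \]
Such a coloring trivially exists for $n=1$ as well. So there is one, say $\chi$, with $n=\max\{1,\lfloor y\rfloor\}\ge y/2$.

Now split the first $\lfloor r/2\rfloor n$ levels into bands of $n$ consecutive levels. If $\bz\in\Omega_{jn}$ and $|\bx|<n$, give the point $\bz\bx$ the color $(j,\chi(\bx))$. This uses at most $r$ colors. A monochromatic replica would lie in a single band, and by the observation above it would give a replica which is monochromatic under $\chi$. Therefore $\HL(k,r)>\lfloor r/2\rfloor n\ge ry/6$.

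A uniform replica in the first $n$ levels is determined by its set of levels and by the last-level words $s_{pp\cdots p}$ of the $i$-th subtree, for all $i$ and all $p\in[b_i]$. So there are fewer than $2^n\prod_ib_i^{nb_i}=K^n$ of them. The same argument now works with $y=B^{k-1}/(2\log K)$.
\end{proof}

The factor $\log r$ is already present for one tree. Pach, Solymosi and Tardos~\cite[Theorem~2(ii)]{PST} proved that if $k,r,n\ge2$ and $n\le\frac16kr\log r$, then the first $n$ levels of the binary tree can be colored with $r$ colors so that no strong subtree of height $k$ is monochromatic.

\begin{lemma}\label{lem:pst}
For all $k,r\ge2$, we have $\HL^*(k,r)\ge\HL(k,r)\ge\frac16kr\log r$.
\end{lemma}

\begin{proof}
Let $n=\lfloor\frac16kr\log r\rfloor$. As $\HL(k,r)\ge2$, we may assume that $n\ge2$, and we take a coloring $\chi$ as above. For a word $x$, let $\pi(x)$ be obtained by changing every nonzero letter to $1$. Color $\bx=(x_1,\dots,x_d)$ by $\chi(\pi(x_1))$. Suppose there is a monochromatic replica of height $k$, and let $(s_\sigma)$ be its subtree in the first tree. Then the words $\pi(s_\sigma)$, where $\sigma$ uses only the letters $0$ and $1$, form a strong subtree of height $k$ of the binary tree which is monochromatic under $\chi$. This is a contradiction, so $\HL(k,r)>n$.
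\end{proof}

Finally, lower bounds for colorings carry over to the density version.

\begin{lemma}\label{lem:transfer}
If $\eps<1/r$, then $\DHL(k,\eps)\ge\HL(k,r)$ and $\DHL^*(k,\eps)\ge\HL^*(k,r)$.
\end{lemma}

\begin{proof}
Let $\chi$ be a coloring of the first $N$ levels, with colors $1,\dots,r$, which has no monochromatic (uniform) replica of height $k$. For large enough $a$, we can partition $\Omega_a$ into sets $Z_1,\dots,Z_r$, each of density at least $\eps$. Let
\[ D=\{\bz\bx:|\bx|<N,\ \bz\in Z_{\chi(\bx)}\}. \]
This set has density at least $\eps$ on each of the $N$ levels $a,\dots,a+N-1$. All points of a (uniform) replica in $D$ have the same prefix $\bz\in\Omega_a$, and deleting it leaves a (uniform) replica which is monochromatic under $\chi$. Hence $D$ contains no (uniform) replica of height $k$.
\end{proof}

\subsection{Putting it together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
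In any $r$-coloring of the first $N$ levels, the densities of some color class on these levels sum to at least $N/r$. So Proposition~\ref{prop:upper}, applied with $\eps=1/r$, gives
\[ \HL(k,r)\le\HL^*(k,r)\le\big\lceil400\,QB^{k-1}r\log(Qr)\big\rceil . \]
Applied directly, it gives the same bound, with $1/\eps$ in place of $r$, for $\DHL(k,\eps)$ and $\DHL^*(k,\eps)$. This proves all the upper bounds.

The lower bounds in Parts~\ref{part:general} and~\ref{part:uniform} follow by averaging the bounds in Lemmas~\ref{lem:random} and~\ref{lem:pst}. For Part~\ref{part:density}, let $r=\lceil1/\eps\rceil-1$. Then $2\le r<1/\eps\le r+1$, so $r\ge1/(2\eps)$ and $\log r\ge\frac12\log(1/\eps)$. The lower bounds now follow from Lemma~\ref{lem:transfer}.
\end{proof}

\section{Examples}\label{sec:examples}

Our first example concerns subsets of a single level. Such a set is a $d$-partite $d$-graph whose vertices are words of length $n$. A classical theorem of Erd\H{o}s~\cite{Erd} finds a complete $d$-partite subgraph in it even when its density is a small negative power of the number of vertices. We can in addition prescribe how the vertices of this subgraph branch. Let $\ex(n,k)$ be the largest density of a subset of $\Omega_n$ which does not contain the last level of a uniform replica of height $k$. The following proposition shows that, for fixed $k$ and large $n$, we have $\ex(n,k)=2^{-\Theta(n/B^k)}$ with implied constants depending only on $\bb$.

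\begin{proposition}\label{prop:turan}
For all $n\ge1$ and $k\ge2$,
\[ \tfrac12K^{-2n/B^{k-1}}\le\ex(n,k)\le Q\cdot2^{-n/(100QB^{k-1})}. \]
\end{proposition}

\begin{proof}
Suppose the density $\eps$ of $E\subseteq\Omega_n$ exceeds the upper bound. Then $100\,QB^{k-1}\log(Q/\eps)\le n$. So Lemma~\ref{lem:iterate} applies with $D=\Omega$, where in~\ref{cond:window} we take the levels $n-m,\dots,n-1$.

For the lower bound, keep each point of $\Omega_n$ independently with probability $p=K^{-2n/B^{k-1}}$. Counting as in Lemma~\ref{lem:random}, at most $K^n$ uniform replicas of height $k$ end on level $n$. The expected number of them whose last level is kept entirely is at most $K^np^{B^{k-1}}=p^{B^{k-1}/2}\le p$. Deleting one point from each such last level leaves, in expectation, at least $pB^n-p\ge pB^n/2$ points.
\end{proof}

Our second example concerns trees which are not homogeneous. For these the density theorem can fail~\cite{BV}, but the bound for colorings remains valid. In a general rooted tree, the nodes of a strong subtree of height $k$ lie on $k$ levels, and each node $s$ not on the last of these has exactly one successor in the subtree at or above each child of $s$.

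\begin{corollary}
Let $T_1,\dots,T_d$ be rooted trees such that every node of $T_i$ has at least one and at most $b_i$ children, and let $N\ge400\,QB^{k-1}r\log(Qr)$, where $k,r\ge2$. Then for every $r$-coloring of the first $N$ levels of their level product, there are strong subtrees of height $k$, on a common set of levels, whose level product is monochromatic.
\end{corollary}

\begin{proof}
For each node of $T_i$, fix a surjection from $[b_i]$ onto its children. Following these maps from the root defines a level-preserving map $\pi_i$ from the words over $[b_i]$ to $T_i$. Pull the coloring back to $\Omega$. By Proposition~\ref{prop:upper}, there is a monochromatic replica of height $k$, with subtrees $S_1,\dots,S_d$. Starting at the root of $S_i$, for each retained node $s$ and each child of $\pi_i(s)$, retain the successor of $s$ in one direction $p$ for which $\pi_i(sp)$ is this child. The images of the retained nodes form the required subtree of $T_i$.
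\end{proof}

\section{Concluding remarks}\label{sec:concluding}

We have shown that, for two or more trees, the Halpern--L\"auchli numbers and their density analogues are exponential in the height of the subtrees, and we have found their order of magnitude in the number of colors. The main question left open is the base of the exponential. Already for two binary trees, we only know that it lies between $2$ and $4$.

By Part~\ref{part:uniform} of Theorem~\ref{thm:main}, no argument which produces uniform replicas can lower the base below $B$. Uniformity can be expensive: for one binary tree and two colors, $\HL^*(k,2)$ has order $2^k$, while $\HL(k,2)$ is linear in $k$ by~\cite{PST}. This suggests that the random coloring is closer to the truth. A proof would have to let different nodes on the same level be continued by different words, while still making all $d$ subtrees branch on the same levels.

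\begin{problem}
Is it true that $\HL(k,r)=(B/b)^{k+o(k)}$ for fixed $d\ge2$, $\bb$ and $r\ge2$?
\end{problem}

For uniform replicas, our bounds are tight when either $k$ or $r$ is fixed, but they can differ by a factor of order $\log r$ when both are large. It would be interesting to decide whether $\HL^*(k,r)=\Theta(B^kr\log r)$ throughout.

\end{document}
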